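\documentclass[letterpaper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{oldtheorem}{Theorem}
\renewcommand{\theoldtheorem}{\Alph{oldtheorem}}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\al}{\alpha}
\newcommand{\dl}{\delta}
\newcommand{\eps}{\varepsilon}
\newcommand{\g}{\gamma}
\newcommand{\ld}{\lambda}
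\newcommand{\s}{\sigma}
\newcommand{\les}{\lesssim}
\newcommand{\ges}{\gtrsim}
\newcommand{\ft}{\widehat}
\newcommand{\wt}{\widetilde}
\newcommand{\cj}{\overline}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\adm}{\mathrm{adm}}

\begin{document}

\title[Multiscale expansions for a.s.~LWP of NLS]
{Multiscale expansions for the probabilistic local Cauchy theory of the cubic nonlinear Schr\"odinger equation at and below $L^2(\R^d)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the cubic nonlinear Schr\"odinger equation on $\R^d$, $d\ge3$, with Wiener randomized initial data. We prove almost sure local well-posedness for every profile in $L^2(\R^d)$, in every dimension. We then go below $L^2$, without renormalizing the equation, and reach every regularity above the probabilistic scaling threshold $-\frac12$ under a non-concentration condition in frequency. On $\R^3$, this covers all profiles in the modulation space $M_{2,q}$, $q<3$, and, for symmetric random coefficients, all radial profiles in $H^s$, $s>-\frac12$. These ranges are optimal for the convergence of the Picard iterates, and the non-concentration condition cannot be dropped.
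\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Nonlinear Schr\"odinger equation}

This paper concerns the cubic nonlinear Schr\"odinger equation (NLS)
\begin{equation}\label{NLS}
i\partial_tu+\Delta u=\pm|u|^2u,\qquad (t,x)\in\R\times\R^d,\quad d\ge3,
\end{equation}
with rough random initial data. The main case is $d=3$, and the sign plays no role. The deterministic Cauchy problem is locally well-posed in $H^s(\R^d)$ for $s\ge\frac{d-2}2$ \cite{CW} and ill-posed below this regularity \cite{CCT}.

Since the works of Bourgain \cite{Bo96} and Burq--Tzvetkov \cite{BT}, it has been understood that random data may behave much better. On $\R^d$, a natural model is the Wiener randomization \cite{ZF,LM,BOP1}. Fix a smooth $\psi$ supported in $[-1,1]^d$ with $\sum_{n\in\Z^d}\psi(\xi-n)=1$. Given a tempered distribution $\phi$ with $\ft\phi\in L^2_{\rm loc}$, set
\begin{equation}\label{rand}
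\phi_n=\psi(D-n)\phi,\qquad a_n=\|\phi_n\|_{L^2},\qquad \phi^\omega=\sum_{n\in\Z^d}g_n(\omega)\phi_n .
\end{equation}
Here the $g_n$ are independent mean-zero complex random variables with
\[
\sup_n\E|g_n|^p<\infty\qquad\text{for every }p<\infty .
\]
We call them \emph{symmetric} if $g_n$ and $-g_n$ have the same law for each $n$, as in the Gaussian, Steinhaus and Bernoulli cases.

B\'enyi, Oh and Pocovnicu proved almost sure local well-posedness on $\R^3$ for $\phi\in H^s$ with $s>\frac14$ in \cite{BOP2}, and introduced higher order expansions in \cite{BOP3} to lower this threshold. The best results known to us are the following.

\begin{oldtheorem}\label{THM:A}
Let $\phi\in H^s(\R^d)$. Then \eqref{NLS} almost surely has a local solution with initial data $\phi^\omega$ in each of the following cases:
\begin{itemize}
\item[(i)] $d=3$ and $s>\frac16$ \textup{(\cite{BOP3}; see \cite{SSW} for $s=\frac16$)};
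\item[(ii)] $s>\max(\frac{d-3}4,\frac{d-4}2)$ \textup{(Casteras, F\"oldes and Uraltsev \cite{CFU})};
\item[(iii)] $d=3$ and $s\ge0$ \textup{(Pocovnicu and Wang \cite{PW})}.
\end{itemize}
\end{oldtheorem}

In (i) and (ii), the solution is a finite sum of multilinear terms plus a remainder of critical or subcritical regularity. Part (iii) relies on the dispersive estimate in $L^4$-based spaces. On the other hand, the probabilistic scaling of Deng, Nahmod and Yue \cite{DNY1,DNY2} predicts the threshold $-\frac12$ in all dimensions. They established the corresponding result on tori, for the renormalized equation with specific Gaussian data. The gap on $\R^d$ is discussed in \cite{CFU}, where it is suggested that negative regularities would require a renormalization.

\subsection{Improved almost sure local well-posedness}

Below $L^2$ the nonlinearity has no a priori meaning, so we define solutions by approximation. A \emph{truncation} is a sequence of compactly supported Fourier multipliers $m_N$ with $|m_N|\le1$ and $m_N\to1$ pointwise. Let $u_N$ be the smooth solution of \eqref{NLS} with data $m_N(D)\phi^\omega$.

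\begin{definition}\label{DEF:LWP}
We say that \eqref{NLS} is \emph{almost surely locally well-posed in $H^\s$ with respect to $\phi^\omega$} if there are a random time $T$ and a random function $u$ such that:
\begin{itemize}
\item[(a)] almost surely, $T>0$, $u\in C([0,T];H^\s)$ and $u(0)=\phi^\omega$;
\item[(b)] for every truncation, $\|u_N-u\|_{C([0,T];H^\s)}\to0$ in probability.
\end{itemize}
The norm in (b) is read as $\infty$ if $u_N$ does not exist on $[0,T]$.
\end{definition}

Our first result removes the dependence on the dimension from Theorem \ref{THM:A}. The spaces $X$ and $\K_0$ are defined in Section \ref{SEC:2}.

\begin{theorem}\label{THM:1}
Let $d\ge3$, $0\le s<1$ and $\phi\in H^s(\R^d)$. Then \eqref{NLS} is almost surely locally well-posed in $H^s$ with respect to $\phi^\omega$. Almost surely, $u$ is the unique solution of the Duhamel formulation of \eqref{NLS} in the class $X\cap\K_0$.
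\end{theorem}

The next result goes below $L^2$. Recall that the norm of the modulation space $M_{2,q}(\R^d)$ is $\|\phi\|_{M_{2,q}}=\|a_n\|_{\ell^q}$, so that $M_{2,2}=L^2$.

\begin{theorem}\label{THM:2}
Let $d\ge3$. Then \eqref{NLS} is almost surely locally well-posed in $H^\s$ with respect to $\phi^\omega$ in each of the following cases:
\begin{itemize}
\item[(i)] $\phi\in M_{2,q}(\R^d)$ with $2\le q<\frac{2d}{d-1}$, and $\s<\frac dq-\frac d2$;
\item[(ii)] $\phi\in H^s(\R^d)$ is radial with $-\frac12<s<0$, the $g_n$ are symmetric, and $\s<s$.
\end{itemize}
\end{theorem}

On $\R^3$, part (i) applies whenever $\ft\phi\in L^q$ with $2\le q<3$, and hence to every $\phi\in L^p$ with $\frac32<p\le2$. It includes the profiles $\ft\phi=\jb\xi^{-1-\eps}$, which do not belong to $H^{-1/2+\eps}$. No counterterm is subtracted from the equation.

Both theorems follow from one statement. For $\theta\ge0$, define the Morrey norm
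\[
\|a\|_\theta^2=\sup_{c\in\R^d,\ R\ge1}R^{-\theta}\sum_{|n-c|\le R}a_n^2 .
\]
Set $\|a\|_*=\|a\|_\theta$ if the $g_n$ are symmetric, and $\|a\|_*=\|a\|_\theta+\|a\|_{\ell^3}$ otherwise.

\begin{theorem}\label{THM:3}
Let $d\ge3$, $0\le\theta<1$ and $0<\dl\le1$. Suppose that for every $L\ge1$ there is a set $\Gamma\subset\Z^d$ with
\begin{equation}\label{H}
\#\Gamma\le L\qquad\text{and}\qquad\|a\ind_{\Gamma^c}\|_*\les L^{-2\dl}.
\end{equation}
Then, for every $\s<-\frac\theta2$, \eqref{NLS} is almost surely locally well-posed in $H^\s$ with respect to $\phi^\omega$.
\end{theorem}

The restriction $\theta<1$ has a simple meaning. Two unit-scale waves with frequencies $n$ and $m$ interact for a time $\jb{n-m}^{-1}$. The wave at frequency $m$ therefore acquires a phase of order $\sum_na_n^2\jb{n-m}^{-1}$, which is bounded when $\|a\|_\theta<\infty$ for some $\theta<1$.

\subsection{The critical regularity}

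Let $z_3^N$ be the cubic Picard iterate of $m_N(D)\phi^\omega$. The following proposition shows in what sense our ranges are sharp.

\begin{proposition}\label{PROP:sharp}
Let the $g_n$ be standard complex Gaussians, and let $m_N=m(\cdot/N)$, where $0\le m\le1$ is smooth, equals $1$ on $B(0,1)$ and is supported in $B(0,2)$. Fix $t>0$.
\begin{itemize}
\item[(i)] For each $s<0$, there is $\phi\in H^s$ with $\E\|z_3^N(t)\|_{H^s}^2\to\infty$.
\item[(ii)] There is a radial $\phi\in M_{2,\frac{2d}{d-1}}\cap\bigcap_{s<-1/2}H^s$ such that $z_3^N(t)$ does not converge in probability in $\mathcal S'(\R^d)$.
\item[(iii)] For each $s<-\frac13$, there are $\phi\in H^s$, $N_k\to\infty$ and $t_k\to0$ such that $\|u_{N_k}(t_k)\|_{H^\s}\to\infty$ in probability for every $\s\in\R$. In particular, almost sure local well-posedness fails for this $\phi$.
\end{itemize}
\end{proposition}

Thus the whole range $s>-\frac12$ is impossible without some condition on frequency concentration. For wave and heat equations on tori, the need for such a condition at negative regularity was observed in \cite{OOPT}.

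\begin{remark}
Parts (i) and (ii) concern the Picard iterate only; compare the notion of variance blowup in \cite{OT}. We do not decide whether the property in Definition \ref{DEF:LWP} holds for every $\phi\in H^s$ when $-\frac13\le s<0$, for every $\phi\in M_{2,2d/(d-1)}$, or for every radial $\phi\in H^{-1/2}$. Our results are local in time. For almost sure scattering with radial profiles of higher regularity, see \cite{SSW,Camps}. We also do not recover the smoother remainders of \cite{BOP3,CFU}.
\end{remark}

\subsection{Multiscale expansions}

A single finite expansion followed by a deterministic argument for the remainder runs into a limit, since the interaction of one high and two low frequencies gains only one derivative. The full power series is not available either, because the moments of its terms grow factorially.

We instead divide the frequency cubes into levels of decreasing size and add one level at a time. Each level is multiplied by a complex parameter, and we propagate bounds on a slowly shrinking polydisc. At each step we expand to a bounded order in the top few levels, keeping the solution generated by the lower levels as a background. Terms with many random factors are negligible by Cauchy's estimates. Every other term has a gap in scale between its random factors and a suitable background (Lemma \ref{LEM:gap}), and a diagram estimate then applies.

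Several ingredients have precedents. Expanding around a background that is independent of the new random variables is due to Bringmann \cite{Bri} and is central to \cite{DNY1,DNY2}. Passing from paired trees to $4$-regular graphs is familiar from the molecules of Deng and Hani \cite{DH}. Lemma \ref{LEM:lin} is in the spirit of Wiener-type lemmas for matrices \cite{Sj}, and shrinking domains of analyticity are standard in KAM theory.

Section \ref{SEC:2} introduces the function spaces, and Section \ref{SEC:3} treats the linearized equation. Section \ref{SEC:4} contains the stochastic estimates. We prove Theorem \ref{THM:3} in Section \ref{SEC:5} and deduce Theorems \ref{THM:1} and \ref{THM:2} in Section \ref{SEC:6}. Appendix \ref{APP} contains the proof of Proposition \ref{PROP:sharp}.

\medskip\noindent
{\bf Notations:} We write $S(t)=e^{it\Delta}$, and $P_n$ for the sharp Fourier projection onto $n+[-\frac12,\frac12)^d$. Throughout, $0<T\le1$ and $L^p_{T,x}=L^p([0,T]\times\R^d)$. Implicit constants never depend on $T$. It suffices to prove Theorem \ref{THM:3} for $\s$ close to $-\frac\theta2$, so we fix
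\[
\theta<\theta_1:=-2\s<\beta<1,\qquad\beta>\tfrac12,\qquad b:=\tfrac1{1+\beta}\in(\tfrac12,\tfrac23).
\]

\section{Strichartz estimates and function spaces}\label{SEC:2}

\subsection{Function spaces and their properties}

For $b'\in\R$, let $\|u\|_{X^{b'}}=\|S(-t)u\|_{H^{b'}_tL^2_x(\R\times\R^d)}$. Let $X$ be the Hilbert space of restrictions to $[0,T]$ of elements of $X^b$. Then $\|u\|_X^2=\sum_n\|P_nu\|_X^2$. We use the following standard facts; see \cite[Section 2.6]{Tao}. We have $X\subset C([0,T];L^2)$, $\|S(t)f\|_X\les\|f\|_{L^2}$, and
\begin{equation}\label{dual}
\bigg\|\int_0^tS(t-t')F(t')\,dt'\bigg\|_X\les\sup_{\|w\|_{X^{1-b}}\le1}\bigg|\int_0^T\!\!\int F\cj w\,dx\,dt\bigg|.
\end{equation}
Moreover, since $b>\frac12$, space-time estimates for free solutions transfer to $X^b$.

Define
\begin{gather*}
\|u\|_W=\sum_n\|P_nu\|_X,\qquad
\|u\|_\K=\sup_{\|w\|_{X^{1-b}}\le1}\|uw\|_{L^2_{T,x}},\\
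\|u\|_Z=\|u\|_\K+\|\jb D^\s u\|_X .
\end{gather*}
The norm $\|u\|_\K$ is monotone in $|u|$ and invariant under spatial translations. Let $p_0=2(d+2)$, and let $\K_0$ be the closure of $L^{p_0}_{T,x}$ in $\K$. Finally, set
\[
\I(u_1,u_2,u_3)=\mp i\int_0^tS(t-t')(u_1\cj{u_2}u_3)(t')\,dt' .
\]

\begin{lemma}\label{LEM:basic}
We have
\begin{align}
\|(P_nu)w\|_{L^2_{T,x}}^2&\les\|P_nu\|_X^2\sum_m\jb{n-m}^{-\beta}\|P_mw\|_{X^{1-b}}^2,\label{bil}\\
\|u\|_\K&\les\|u\|_{L^{p_0}_{T,x}}\les T^{1/p_0}\|u\|_W,\label{emb}\\
\|\I(u_1,u_2,u_3)\|_X&\les\|u_i\|_X\|u_j\|_\K\|u_k\|_\K\quad\text{for }\{i,j,k\}=\{1,2,3\},\label{tri}\\
\|\I(u_1,u_2,u_3)\|_W&\les T^{1/2}\textstyle\prod_i\|u_i\|_W.\label{alg}
\end{align}
If $u_i=P_{n_i}u_i$ and $D=\operatorname{diam}\{n_1,n_2,n_3\}$, then
\begin{equation}\label{unit}
\|\I(u_1,u_2,u_3)\|_X\les\jb D^{-\beta}\textstyle\prod_i\|u_i\|_X .
\end{equation}
\end{lemma}

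\begin{proof}
The bilinear Strichartz estimate on unit cubes (cf.~\cite{Bo98}) reads
\[
\|S(t)P_nf\cdot S(t)P_mh\|_{L^2_{T,x}}\les\jb{n-m}^{-1/2}\|f\|_{L^2}\|h\|_{L^2}.
\]
For $|n-m|\les1$ it follows from Bernstein's inequality. Otherwise it follows from Plancherel's theorem and Cauchy--Schwarz, since the gradient of $\xi\mapsto|\xi|^2+|\zeta-\xi|^2$ has size $|n-m|$ on the relevant set. Hence $w\mapsto P_nu\,P_mw$ maps $X^b$ to $L^2_{T,x}$ with norm $\les\jb{n-m}^{-1/2}\|P_nu\|_X$. By Bernstein's inequality, it maps $X^0$ to $L^2_{T,x}$ with norm $\les\|P_nu\|_X$. Interpolating, with $1-b=\beta b$, and using almost orthogonality in $m$, we obtain \eqref{bil}.

The Strichartz embedding $X^b\subset L^{2(d+2)/d}_{t,x}$ and interpolation with $X^0=L^2_{t,x}$ give $X^{1-b}\subset X^{b/2}\subset L^{2(d+2)/(d+1)}_{t,x}$. H\"older's and Bernstein's inequalities now yield \eqref{emb}. The bound \eqref{tri} follows from \eqref{dual} and Cauchy--Schwarz.

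If $u_i=P_{n_i}u_i$, only test functions $w$ at frequency $n_1-n_2+n_3+O(1)$ contribute to \eqref{dual}. Applying \eqref{bil} to $u_1u_2$ and $u_3w$ gives the factor $\jb{n_1-n_2}^{-\beta}$. By symmetry we also get $\jb{n_3-n_2}^{-\beta}$, which proves \eqref{unit}. Using instead $\|u_1u_2\|_{L^2_{T,x}}\les T^{1/2}\|u_1\|_X\|u_2\|_X$ and summing over the $n_i$ gives \eqref{alg}.
\end{proof}

\subsection{Complexification}

To obtain holomorphic dependence on parameters, we work with pairs $u=(u^+,u^-)$, equipped with the scalar multiplication $\ld u=(\ld u^+,\cj\ld u^-)$. We set
\[
\I(u_1,u_2,u_3)=\big(\I(u_1^+,u_2^-,u_3^+),\ \I(u_1^-,u_2^+,u_3^-)\big).
\]
This map is trilinear over $\C$. The operators $P_n$ and $S(t)$ act componentwise. We put $|u|^2=|u^+|^2+|u^-|^2$, and likewise for $\|u\|_X^2$. Lemma \ref{LEM:basic} remains valid. From now on all functions are pairs, and a scalar function $f$ is identified with $(f,f)$.

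Fix a small constant $c_0>0$. If $u,u'\in X$ solve $u=S(t)f+\I(u,u,u)$ with data $f,f'$, and $\|u\|_\K,\|u'\|_\K\le c_0$, then \eqref{tri} gives
\begin{equation}\label{diff}
\|u-u'\|_X\les\|f-f'\|_{L^2}.
\end{equation}
In particular, such solutions are unique. If $f^+=f^-$, uniqueness forces $u^+=u^-$, and we recover a solution of \eqref{NLS}.

\section{On the linearized equation}\label{SEC:3}

Given $U\in W$, let
\[
\TT_Uw=\I(w,U,U)+\I(U,w,U)+\I(U,U,w),\qquad\LL_U=(1-\TT_U)^{-1}.
\]
By \eqref{tri}, $\LL_U$ is bounded on $X$ when $\|U\|_\K\le c_0$. The following lemma controls $\LL_U$ on $W$, with a loss that is only polynomial in $\|U\|_W$.

\begin{lemma}\label{LEM:lin}
Let $\|U\|_\K\le c_0$ and $\|U\|_W\le A$, where $A\ge2$. Then there is an even $\kappa\ge0$ with $\|\kappa\|_{\ell^1(\Z^d)}\les A^{8d}$ such that
\[
\|P_n\LL_UP_{n'}\|_{X\to X}\le\kappa(n-n')+\kappa(n+n').
\]
In particular, $\|\LL_U\|_{W\to W}\les A^{8d}$.
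\end{lemma}

\begin{proof}
Let $R$ be an odd integer. For $j\in\Z^d$, put $Q_j=Rj+[-\frac R2,\frac R2]^d$ and $\Pi_j=\sum_{n\in Q_j}P_n$. When $|j-j'|_\infty\le1$, we use the bound $\|\Pi_j\TT_U\Pi_{j'}\|\les c_0^2$.

When $|j-j'|_\infty\ge2$, we replace the two factors $U$ by $P_{n_1}U$ and $P_{n_2}U$. The resulting operator vanishes unless $j-j'$ or $j+j'$ belongs to a set of $O(1)$ points determined by $n_1,n_2$. The point $n_1$ is at distance at least $R/2$ from $Q_j$ or from $Q_{j'}$. In \eqref{dual}, we pair $P_{n_1}U$ with the function localized to that cube, and $P_{n_2}U$ with the remaining function. By \eqref{bil}, the operator norm is $\les R^{-1/4}\|P_{n_1}U\|_X\|P_{n_2}U\|_X$.

Summing over $n_1,n_2$, we find an even $\mu\ge0$ such that
\[
\|\Pi_j\TT_U\Pi_{j'}\|\le\mu(j-j')+\mu(j+j'),\qquad\|\mu\|_{\ell^1}\les c_0^2+A^2R^{-1/4}.
\]
For $c_0$ small and a suitable $R\sim A^8$, we have $\|\mu\|_{\ell^1}\le\frac14$. The power $\TT_U^k$ satisfies the same bound with $\mu$ replaced by $2^{k-1}\mu^{*k}$. Hence $\LL_U$ satisfies it with an even $\wt\mu$ such that $\|\wt\mu\|_{\ell^1}\le2$. It remains to take $\kappa(n)=\sum_{|j-n/R|_\infty\le1}\wt\mu(j)$.
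\end{proof}

\section{On the higher order terms}\label{SEC:4}

\subsection{Levels and Taylor coefficients}

Assume \eqref{H} and let $L_j=2^{2^j}$, $j\ge0$. By taking unions, we find increasing sets $\Gamma_j$ which exhaust $\Z^d$ and satisfy
\begin{equation}\label{levels}
\#\Gamma_j\les L_j,\qquad\|a\ind_{\Lambda_j}\|_*\les L_j^{-\dl},
\end{equation}
where $\Lambda_j=\Gamma_j\setminus\Gamma_{j-1}$ and $\Gamma_{-1}=\emptyset$. In particular, $a$ is bounded. Let
\[
G_j=S(t)\sum_{n\in\Lambda_j}g_n\phi_n .
\]
For a multi-index $\al=(\al_0,\dots,\al_J)$, write $|\al|=\sum_j\al_j$ and $[\al]=\prod_jL_j^{\al_j}$. Given $U$ as in Lemma \ref{LEM:lin}, define $Y_0=U$, $Y_{e_j}=\LL_UG_j$ and
\begin{equation}\label{Y}
Y_\al=\LL_U\sum_{\substack{\al^1+\al^2+\al^3=\al\\ \al^1,\al^2,\al^3\ne\al}}\I(Y_{\al^1},Y_{\al^2},Y_{\al^3}),\qquad|\al|\ge2.
\end{equation}
If $U$ is a solution, these are the Taylor coefficients in $\ld$ of the solution obtained by adding $\sum_j\ld_jG_j$ to its linear part. Set
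\[
M=\frac2{\beta-\theta_1},\qquad C_*=1+Md.
\]

\begin{proposition}\label{PROP:Y}
Let $U$ be deterministic, with $\|U\|_\K\le c_0$ and $\|U\|_W\le A$, where $A\ge2$. Let $\al=(\al_0,\dots,\al_J)$, $k=|\al|\ge1$ and $\eps>0$. Then
\begin{align}
\E\|Y_\al\|_Z&\les_{k,\eps}A^{17dk}L_J^\eps[\al]^{-\dl},\label{YZ}\\
\E\|Y_\al\|_W&\les_kA^{17dk}L_J^{C_*}[\al]^{-\dl}.\label{YW}
\end{align}
\end{proposition}

It is essential that $C_*$ does not depend on $k$. We first prove two elementary lemmas.

\subsection{Counting and moment estimates}

\begin{lemma}\label{LEM:count}
For $x=(x_1,\dots,x_p)\in(\Z^d)^p$, let $\ell_\mu(x)=\sum_ic_{\mu i}x_i+c_\mu$ be finitely many affine maps, where the real matrix $(c_{\mu i})$ has rank $p$. Then, for nonnegative sequences $a^1,\dots,a^p$,
\[
\sum_x\prod_ia^i(x_i)^2\prod_\mu\jb{\ell_\mu(x)}^{-\theta_1}\les\prod_i\|a^i\|_\theta^2,
\]
uniformly in the vectors $c_\mu$.
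\end{lemma}

\begin{proof}
After discarding some maps, we may assume that the matrix is square. Since $\theta_1>\theta$, a dyadic decomposition reduces the claim to bounding the sum of $\prod_ia^i(x_i)^2$ over $\{|\ell_\mu|\le R_\mu\ \forall\mu\}$ by $C\prod_\mu R_\mu^\theta\prod_i\|a^i\|_\theta^2$, for $R_\mu\ge1$. On this set,
\[
x_i=x_i^0+\sum_\mu v_{\mu i}y_\mu,\qquad|y_\mu|\le R_\mu,
\]
where $v_1,\dots,v_p$ is a fixed basis of $\R^p$. Suppose that $R_1$ is the largest radius, and choose $i$ with $v_{1i}\ne0$. Then $x_i$ lies in a ball of radius $O(R_1)$. Fix $x_i$ and eliminate $y_1$. The other variables lie in a set of the same form, with radii $R_2,\dots,R_p$ and basis $v_\mu-(v_{\mu i}/v_{1i})v_1$, $\mu\ge2$. We conclude by induction on $p$.
\end{proof}

Call $(\bn,\bn')\in(\Z^d)^k\times(\Z^d)^k$ \emph{admissible} if each value among its $2k$ entries occurs at least twice or, in the symmetric case, an even number of times. The $2k$ positions can then be partitioned into pairs and triples on which the entries are constant. In the symmetric case, only pairs are needed.

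\begin{lemma}\label{LEM:mom}
Let $g_\bn=\prod_{i=1}^k\wt g_{n_i}$, where in each position $\wt g$ denotes either $\operatorname{Re}g$ or $\operatorname{Im}g$. For finitely supported scalar coefficients and $p<\infty$,
\[
\Big\|\sum_\bn c(\bn)g_\bn\Big\|_{L^p(\Omega)}^2\les_{k,p}\sum_{\adm}|c(\bn)|\,|c(\bn')| .
\]
For $p=2$, the same holds for coefficients in a Hilbert space.
\end{lemma}

\begin{proof}
For $p=2$, expand the square. Now let $p$ be even and expand the $p$th power. The expectation of each monomial is $O(1)$. It vanishes unless each index occurs at least twice, or an even number of times in the symmetric case.

Let $\mathsf g_n$ be independent standard real Gaussians. Set $h_n=\mathsf g_n$ in the symmetric case and $h_n=\mathsf g_n^2-1$ otherwise. Monomials in the $h_n$ have nonnegative expectation, and the expectation is at least $1$ under the preceding condition. Our $p$th moment is therefore $\les\E(\sum_\bn|c(\bn)|\prod_ih_{n_i})^p$. By Gaussian hypercontractivity, all $L^p$-norms of a Gaussian polynomial of bounded degree are comparable \cite[Theorem 5.10]{Jan}. The case $p=2$, applied to the $h_n$, finishes the proof.
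\end{proof}

\subsection{Proof of Proposition \ref{PROP:Y}}

Write $L=L_J$.

\smallskip\noindent
{\bf $\bullet$ Step 1: Reduction to unit cubes.}
By \eqref{Y}, $Y_\al$ is a sum of $O_k(1)$ terms indexed by ternary trees. Each tree has $k$ random leaves, of which $\al_j$ carry $G_j$. Each internal vertex carries $\I$ and has at most one child equal to $U$. Hence there are at most $k-1$ internal vertices, at most $k-1$ leaves $U$, and at most $2k-1$ factors $\LL_U$.

By Lemma \ref{LEM:lin}, we can write $\LL_U=\sum_\pm\sum_\ell\LL^{\pm,\ell}$, where $\LL^{\pm,\ell}$ maps the cube $n'$ to the cube $\pm n'+\ell$ with norm at most $2\kappa(\ell)$. We also write $U=\sum_\ell P_\ell U$. We split $\phi_n$, and the output of each $\I$, into $O(1)$ unit cubes, and we split $g_n$ into its real and imaginary parts.

This represents $Y_\al$ as a linear combination, with coefficients of total size $\les_k(A^{8d})^{2k}A^k\le A^{17dk}$, of terms
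\[
Y=\sum_\bn g_\bn\,y(\bn).
\]
Here $n_i$ ranges over the level $\Lambda_j$ of the $i$th random leaf. The deterministic function $y(\bn)$ is localized to a single cube $m(\bn)$. The frequencies on the tree obey the following rules.
\begin{itemize}
\item[(R1)] The frequencies at the two ends of an edge are related by a fixed map $n\mapsto\pm n+\text{const}$. The frequency is $n_i$ at the $i$th random leaf, a constant at a leaf $U$, and $m(\bn)$ at the root end of the outgoing edge of the tree.
\item[(R2)] At an internal vertex with input frequencies $\xi_1,\xi_2,\xi_3$, the output frequency is $\xi_1-\xi_2+\xi_3+e$, where $e=O(1)$ is fixed.
\end{itemize}
Let $D_v(\bn)$ be the diameter of the three input frequencies at the internal vertex $v$. By \eqref{unit},
\begin{equation}\label{ybd}
\|y(\bn)\|_X\les\rho(\bn)\prod_v\jb{D_v(\bn)}^{-(\beta-\theta_1)},\qquad
\rho(\bn):=\prod_ia_{n_i}\prod_v\jb{D_v(\bn)}^{-\theta_1}.
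\end{equation}
It suffices to prove \eqref{YZ} and \eqref{YW} for $Y$, without the factor $A^{17dk}$, uniformly in the constants appearing in (R1) and (R2).

\smallskip\noindent
{\bf $\bullet$ Step 2: The diagram estimate.} We claim that
\begin{equation}\label{diag}
\sup_{m_0}\sum_{\adm}\rho(\bn)\rho(\bn')\jb{m(\bn)-m_0}^{-\theta_1}\les[\al]^{-2\dl}.
\end{equation}
Take two copies of the tree, and fix a partition of their $2k$ random leaves into pairs and triples, each block within one level. A triple at level $j$ contributes $\sum_{n\in\Lambda_j}a_n^3\les L_j^{-3\dl}$. We may therefore freeze the indices of the triples, provided that the remaining bound is uniform in them. Let $x_1,\dots,x_p$ be the indices of the pairs.

We build a multigraph on the internal vertices of the two trees and two further vertices $\star$ and $\dagger$. Merge the two leaf edges of each pair into one edge. Attach to $\star$ all other leaf edges and the root edge of the first tree. Attach to $\dagger$ the root edge of the second tree.

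Every internal vertex has degree $4$, and $\dagger$ has degree $1$. By parity, $\star$ has odd degree and lies in the same component as $\dagger$. Each internal vertex is connected to $\star$ or $\dagger$ within its own tree. The graph is thus connected and has an Euler trail from $\star$ to $\dagger$.

The trail visits each internal vertex $v$ twice. Let $\ell_v(x)$ be the difference between the frequencies at $v$ of the two edges used in the first visit. By (R2), $\jb{\ell_v}\les\jb{D_v}$.

The affine maps $\ell_v$ and $m(\bn)-m_0$ have full rank in $x$. To see this, set all constants equal to zero and suppose that these maps vanish. Follow the trail. An edge leaving $\star$ has frequency zero. At the first visit to $v$, the outgoing edge has frequency zero because $\ell_v=0$. At the second visit, three of the four frequencies at $v$ vanish, and hence so does the fourth, by (R2). All edges thus have frequency zero, so $x=0$.

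Only $O_k(1)$ matrices arise in this way. By Lemma \ref{LEM:count} and \eqref{levels}, each pair at level $j$ contributes $L_j^{-2\dl}$. This proves \eqref{diag}.

\smallskip\noindent
{\bf $\bullet$ Step 3: Proof of \eqref{YZ}.}
Lemma \ref{LEM:mom} and \eqref{diag} with $m_0=0$ give
\[
\E\|\jb D^\s Y\|_X^2\les\sum_m\jb m^{-\theta_1}\E\|P_mY\|_X^2\les[\al]^{-2\dl}.
\]
For the $\K$-norm, consider the deterministic function $Q\ge0$ defined by
\[
Q(t,x)^2=\sum_{\adm}|y(\bn)(t,x)|\,|y(\bn')(t,x)| .
\]
Given $\|w\|_{X^{1-b}}\le1$, let $H(m)=\sum_{m_0}\jb{m-m_0}^{-\beta}\|P_{m_0}w\|_{X^{1-b}}^2$. By \eqref{bil}, the symmetry between $\bn$ and $\bn'$, and \eqref{diag},
\begin{align*}
\|Qw\|_{L^2_{T,x}}^2&\les\sum_{\adm}\rho(\bn)\rho(\bn')H(m(\bn))^{1/2}H(m(\bn'))^{1/2}\\
&\le\sum_{\adm}\rho(\bn)\rho(\bn')H(m(\bn))\les[\al]^{-2\dl}.
\end{align*}
Hence $\|Q\|_\K\les[\al]^{-\dl}$. We also have the crude bound
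\[
\|Q\|_{L^{p_0}_{T,x}}\le\sum_\bn\|y(\bn)\|_{L^{p_0}_{T,x}}\les L^k .
\]

Let $Y'=Y\ind_{\{|Y|>L^\eps Q\}}$. Lemma \ref{LEM:mom} gives $\|Y(t,x)\|_{L^p(\Omega)}\les Q(t,x)$ for every $p<\infty$. Therefore $\E|Y'|^{p_0}\les L^{-\eps(p-p_0)}Q^{p_0}$ pointwise, for $p>p_0$. Taking $p$ large, we get $\E\|Y'\|_{L^{p_0}_{T,x}}\les L^{-k}\le[\al]^{-\dl}$. Since $|Y|\le L^\eps Q+|Y'|$, the bound \eqref{YZ} follows from \eqref{emb}.

\smallskip\noindent
{\bf $\bullet$ Step 4: Proof of \eqref{YW}.}
For a set $F$ of internal vertices, let $Y_F$ be the part of $Y$ for which $\{v:D_v(\bn)>L^M\}=F$. For such $\bn$, \eqref{ybd} gives $\|y(\bn)\|_X\les L^{-2|F|}\rho(\bn)$. By Lemma \ref{LEM:mom} and \eqref{diag} with $m_0=m$,
\[
\E\|P_mY_F\|_X\les L^{-2|F|}[\al]^{-\dl}\qquad\text{for every }m.
\]
At a vertex outside $F$, the output frequency equals the first input frequency up to $O(L^M)$. By induction on the tree, $m(\bn)$ is within $O(L^M)$ of a fixed affine function of at most $2|F|+1$ of the indices $n_i$. Each index takes $O(L)$ values, so $P_mY_F\ne0$ for at most $O(L^{2|F|+1+Md})$ values of $m$. Summing over $m$ and $F$ proves \eqref{YW}. \qed

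\section{Proof of Theorem \ref{THM:3}}\label{SEC:5}

\subsection{Parameters and the gap lemma}

Set
\[
\g=\frac\dl8,\quad C_0=2C_*,\quad K=\Big\lceil\frac{8dC_*}\g\Big\rceil,\quad B=(17dC_0+3)K,\quad\eta=\frac\g{17dC_0}.
\]
Choose an integer $h$ with $2^{-h}\le\eta/2$, and then an integer $\nu$ such that
\begin{equation}\label{nu}
(1-\eta/2)^{-\lfloor\nu/h\rfloor}>K+2\nu B/\g .
\end{equation}
Implicit constants may depend on these parameters, but not on $J$.

\begin{lemma}\label{LEM:gap}
Let $b_0\ge1$ and $b_1,\dots,b_\nu\ge0$. Put $k_i=\sum_{l<i}b_l$ and $w_i=\sum_{l<i}2^{-l}b_l$. If $w_{\nu+1}\le K+2\nu B/\g$, then $2^{-i}k_i\le\eta w_i$ for some $1\le i\le\nu+1$.
\end{lemma}

\begin{proof}
For $i>h$, splitting the sum at $l=i-h$ gives
\[
2^{-i}k_i\le(w_i-w_{i-h})+2^{-h}w_i .
\]
If the conclusion fails, then $w_{i-h}\le(1-\eta/2)w_i$ for all $h<i\le\nu+1$. Since $w_i\ge1$ for all $i\ge1$, this contradicts \eqref{nu}.
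\end{proof}

\subsection{The inductive step}

Let $\mathbb D_J\subset\C^{J+1}$ be the closed polydisc $\{|\ld_j|\le R_j^J,\ 0\le j\le J\}$, where
\[
R_j^J=\frac{J+2}{J+1}\,L_j^{\g\max(0,\,1-(J-j)/\nu)} .
\]
Then $1\le R_j^J\le2L_j^\g$, and
\begin{equation}\label{radii}
\frac{R_j^J}{R_j^{J-1}}\le1-\frac1{(J+1)^2}\ \ \text{for }j<J,\qquad
\frac{R_j^J}{R_j^{J-1}}\le L_j^{-\g/\nu}\ \ \text{for }J-\nu\le j<J.
\end{equation}
Let $\PP(J)$ be the following statement: for every $\ld\in\mathbb D_J$, the equation
\begin{equation}\label{eqJ}
u=\sum_{j\le J}\ld_jG_j+\I(u,u,u)
\end{equation}
has a solution $U_J(\ld)\in W$ with
\[
\|U_J(\ld)\|_\K<c_0(1-2^{-J})\qquad\text{and}\qquad\|U_J(\ld)\|_W<L_J^{C_0}.
\]
This solution is unique by \eqref{diff}. By Lemma \ref{LEM:lin} and the implicit function theorem in $W$, it persists and varies holomorphically under small perturbations of the linear part. Thus $U_J$ is holomorphic near $\mathbb D_J$. By compactness, $\PP(J)$ is an open condition on $G_0,\dots,G_J$. Both $\PP(J)$ and $U_J$ depend only on $\{g_n\}_{n\in\Gamma_J}$.

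\begin{proposition}\label{PROP:step}
For all sufficiently large $J$, the following holds outside an event of probability $O(L_J^{-\g})$. If $\PP(j)$ holds for $J-\nu-1\le j<J$, then $\PP(J)$ holds and
\begin{equation}\label{inc}
\sup_{\mathbb D_J}\|U_J-U_{J-1}\|_Z\le L_J^{-\g}.
\end{equation}
\end{proposition}

\begin{proof}
Write $L=L_J$. We discard the event $\sum_{n\in\Gamma_J}|g_n|a_n>L^2$, which has probability $O(L^{-1})$. Then $\|G_J\|_W\les L^2$.

For $0\le r\le K$, let $V_r$ be the coefficient $Y_{re_J}$ in \eqref{Y} with background $U=U_{J-1}(\ld_0,\dots,\ld_{J-1})$. It is holomorphic near $\mathbb D_{J-1}$. Lemma \ref{LEM:lin} and \eqref{alg} give the crude bound
\begin{equation}\label{crude}
\sup_{\mathbb D_{J-1}}\|V_r\|_W\les L^{(17dC_0+2)r}\le L^{B-K},\qquad1\le r\le K.
\end{equation}
The main point is to improve it to
\begin{equation}\label{main}
\sup_{\mathbb D_J}\|V_r\|_Z\les L^{-4\g r},\qquad\sup_{\mathbb D_J}\|V_r\|_W\les L^{C_*-4\g r},\qquad1\le r\le K.
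\end{equation}
Expand $V_r=\sum_\al\ld^\al V_{r,\al}$ in the variables $\ld_{J-\nu},\dots,\ld_{J-1}$. The coefficients $V_{r,\al}$ are functions of the remaining variables.

\smallskip\noindent
{\bf $\bullet$ Case (1):} $[\al]>L^{2\nu B/\g}$.

By Cauchy's estimates, \eqref{radii} and \eqref{crude}, on $\mathbb D_J$ we have
\[
\|\ld^\al V_{r,\al}\|_W\les L^{B-K}[\al]^{-\g/\nu}\le L^{-K}[\al]^{-\g/(2\nu)}.
\]
The sum over all these $\al$ is $O(L^{-K})$. This is acceptable for both bounds in \eqref{main}, since $\|\cdot\|_Z\les\|\cdot\|_W$.

\smallskip\noindent
{\bf $\bullet$ Case (2):} $[\al]\le L^{2\nu B/\g}$.

Since $L_{J-l}=L^{2^{-l}}$, there are $O(1)$ such $\al$, and each has $|\al|=O(1)$. Apply Lemma \ref{LEM:gap} with $b_0=r$ and $b_l=\al_{J-l}$, and let $i$ be the index it provides. Put
\[
\wt\al=re_J+\sum_{J-i<j<J}\al_je_j,\qquad\text{so that}\quad|\wt\al|=k_i,\quad[\wt\al]=L^{w_i}\ge L^r.
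\]
Let $Y_{\wt\al}$ be given by \eqref{Y} with background $U_{J-i}(\ld_0,\dots,\ld_{J-i})$. By uniqueness of the solution and of its Taylor expansion, $V_{r,\al}$ is the coefficient of $\prod_{J-\nu\le j\le J-i}\ld_j^{\al_j}$ in $Y_{\wt\al}$. For either norm in \eqref{main}, Cauchy's estimates therefore give
\begin{equation}\label{cauchy}
\sup_{\mathbb D_J}\|\ld^\al V_{r,\al}\|\les[\wt\al]^\g\sup_{\mathbb D_J}\|Y_{\wt\al}\|.
\end{equation}
By Cauchy's integral formula and \eqref{radii}, the last supremum is at most $(J+1)^{2J}\les L^{\g/2}$ times the average of $\|Y_{\wt\al}\|$ over the distinguished boundary of $\mathbb D_{J-i}$.

Now condition on $\{g_n\}_{n\in\Gamma_{J-i}}$, on the event that $\PP(J-i)$ holds. The background is then deterministic, and the levels occurring in $\wt\al$ are independent of it. We apply Proposition \ref{PROP:Y} with $\eps=\g/2$ and $A=L_{J-i}^{C_0}$. By the choice of $i$,
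\[
A^{17dk_i}=L^{17dC_02^{-i}k_i}\le L^{\g w_i}=[\wt\al]^\g .
\]
By Markov's inequality, outside an event of probability $O(L^{-\g})$,
\[
\sup_{\mathbb D_J}\|Y_{\wt\al}\|_Z+L^{-C_*}\sup_{\mathbb D_J}\|Y_{\wt\al}\|_W\le L^{2\g}[\wt\al]^{\g-\dl}.
\]
Insert this in \eqref{cauchy} and use $L^{2\g}[\wt\al]^{2\g-\dl}\le[\wt\al]^{-4\g}\le L^{-4\g r}$. This completes the proof of \eqref{main}.

\smallskip
It remains to correct the approximate solution $V=\sum_{r=0}^K\ld_J^rV_r$. Recall that $|\ld_J|\le2L^\g$ and $\|V_0\|_W\le L_{J-1}^{C_0}=L^{C_*}$. On $\mathbb D_J$, we thus have
\[
\|\ld_J^rV_r\|_W\les L^{C_*-3\g r}\quad(0\le r\le K),\qquad\|V-U_{J-1}\|_Z\les L^{-3\g}.
\]
For large $J$, it follows that $\|V\|_\K\le c_0$, and Lemma \ref{LEM:lin} gives $\|\LL_V\|_{W\to W}\les L^{8dC_*}$. By \eqref{Y}, the error of $V$ in \eqref{eqJ} is
\[
\mathcal E=\sum_{\substack{0\le r_1,r_2,r_3\le K\\ r_1+r_2+r_3>K}}\ld_J^{r_1+r_2+r_3}\I(V_{r_1},V_{r_2},V_{r_3}),\qquad
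\|\mathcal E\|_W\les L^{3C_*-24dC_*}.
\]
The function $V+v$ solves \eqref{eqJ} if and only if
\[
v=\LL_V\big(\mathcal E+\TT_vV+\I(v,v,v)\big).
\]
By \eqref{alg}, the right-hand side is a contraction on the ball $\|v\|_W\le L^{-10dC_*}$ for large $J$. Hence $U_J=V+v$ satisfies \eqref{inc} and $\|U_J\|_W\les L^{C_*}$. Since $L^{-\g}\le c_02^{-J}$ and $C_0=2C_*$, we obtain $\PP(J)$ for large $J$.
\end{proof}

\subsection{Construction and convergence of the solutions}

Fix a large $J_0$. Outside an event of probability $O(L_{J_0-\nu}^{-1})$, we have $\sum_{n\in\Gamma_j}|g_n|a_n\le L_j^2$ for $J_0-\nu\le j\le J_0$. The linear part of the $j$th equation \eqref{eqJ} then has $W$-norm $O(L_j^{2+\g})$. By \eqref{alg} and \eqref{emb}, a contraction argument gives $\PP(j)$ for these $j$, provided that $T=T(J_0)>0$ is a sufficiently small deterministic number.

With this $T$, let $\Omega_{J_0}$ be the event that $\PP(J)$ holds for all $J\ge J_0-\nu$ and \eqref{inc} holds for all $J>J_0$. By Proposition \ref{PROP:step},
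\[
P(\Omega_{J_0}^c)\les L_{J_0-\nu}^{-\g}\longrightarrow0\qquad\text{as }J_0\to\infty .
\]
For almost every $\omega$, we may thus choose the least $J_0$ with $\omega\in\Omega_{J_0}$ and set $T(\omega)=T(J_0)$.

On $\Omega_{J_0}$, the function $u^J=U_J(1,\dots,1)$ is bounded and solves \eqref{NLS}. It is therefore the smooth solution with data $\sum_{n\in\Gamma_J}g_n\phi_n$. By \eqref{inc}, $u^J$ converges in $Z\subset C([0,T];H^\s)$ to a limit $u$, with
\begin{equation}\label{lim}
\|u\|_\K\le c_0,\qquad\|u-u^J\|_Z\les L_J^{-\g}.
\end{equation}
Since $\sum_n\jb n^{2\s}a_n^2<\infty$, the data converge almost surely in $H^\s$ to $\phi^\omega$. This proves part (a) of Definition \ref{DEF:LWP}.

Now let $\{m_N\}$ be a truncation. Our estimates used only the inequality $\|\phi_n\|_{L^2}\le a_n$. Hence they apply to $m_N(D)\phi$, with the same levels and constants. Denote the corresponding objects by $\PP_N(J)$ and $u_N^J$.

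Fix $J_1>J_0$. For each $j$, we have $m_N(D)G_j\to G_j$ in $W$. Let $\omega\in\Omega_{J_0}$. By openness, $\PP_N(j)$ holds for $J_1-\nu\le j\le J_1$ once $N$ is large, and $u_N^{J_1}\to u^{J_1}$ in $W$. Outside an event of probability $O(L_{J_1}^{-\g})$, Proposition \ref{PROP:step} then yields $\PP_N(J)$ and \eqref{inc} for all $J>J_1$. Since $m_N$ has compact support, $u_N=u_N^J$ for large $J$. It follows that, for a suitable constant $C$,
\[
\limsup_{N\to\infty}P\Big(\Omega_{J_0}\setminus\big\{\|u_N\|_\K\le c_0,\ \|u_N-u\|_Z\le CL_{J_1}^{-\g}\big\}\Big)\les L_{J_1}^{-\g}.
\]
Letting $J_1\to\infty$ proves part (b), and hence Theorem \ref{THM:3}. It also shows that $\|u_N\|_\K\le c_0$ with probability tending to $1$. \qed

\section{Proofs of Theorems \ref{THM:1} and \ref{THM:2}}\label{SEC:6}

\begin{proof}[Proof of Theorem \ref{THM:2}]
(i) Choose $q_1\in(q,\frac{2d}{d-1})$ so close to $q$ that $\theta=d(1-\frac2{q_1})$ satisfies $\s<-\frac\theta2$. Then $\theta<1$ and $q_1<3$. By H\"older's inequality, $\|\cdot\|_*\les\|\cdot\|_{\ell^{q_1}}$. Let $\Gamma$ index the $\lfloor L\rfloor$ largest values of $a_n$. Outside $\Gamma$ we have $a_n\les L^{-1/q}$, and hence
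\[
\|a\ind_{\Gamma^c}\|_{\ell^{q_1}}\les L^{\frac1{q_1}-\frac1q}.
\]
This is \eqref{H}.

(ii) Choose $\theta$ with $-2s<\theta<\min(1,-2\s)$. Since $\ft\phi$ is radial, for any ball $\mathcal B$ of radius $R\ge1$ and any dyadic $N\ge1$,
\[
\int_{\mathcal B\cap\{|\xi|\sim N\}}|\ft\phi|^2\les\min\Big(1,\frac RN\Big)^{d-1}N^{-2s}\le R^\theta N^{-2s-\theta}.
\]
Summing over $N\ges L^{1/d}$ gives \eqref{H}, with $\Gamma$ a ball of radius comparable to $L^{1/d}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{THM:1}]
As $L^2=M_{2,2}$, the construction of Section \ref{SEC:5} applies. The data of $u^J$ converge almost surely in $L^2$. By \eqref{diff} and \eqref{lim}, $u^J\to u$ in $X\cap\K$. Hence $u\in X\cap\K_0$, and \eqref{tri} lets us pass to the limit in the Duhamel formula.

By \eqref{emb}, the $\K$-norm of an element of $\K_0$ over a time interval tends to $0$ uniformly with the length of the interval. Applying \eqref{diff} on successive short intervals gives uniqueness in $X\cap\K_0$. The bound \eqref{diff} also gives $u_N\to u$ in $C([0,T];L^2)$ in probability.

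Finally, let $0<s<1$, and let $\tau_y$ denote translation by $y\in\R^d$. Translates of solutions are solutions with the same $\K$-norm. When $\|u_N\|_\K\le c_0$, \eqref{diff} therefore gives
\[
\|u-\tau_yu\|_{L^\infty_TL^2_x}+\|u_N-\tau_yu_N\|_{L^\infty_TL^2_x}\les\|\phi^\omega-\tau_y\phi^\omega\|_{L^2}.
\]
Recall that $\|f\|_{\dot H^s}^2\sim\int|y|^{-d-2s}\|f-\tau_yf\|_{L^2}^2\,dy$, and that $\phi^\omega\in H^s$ almost surely. Dominated convergence shows that $u\in C([0,T];H^s)$. Applied along almost surely convergent subsequences, it also shows that $u_N\to u$ in this space in probability.
\end{proof}

\appendix

\section{On the sharpness of the regularity thresholds}\label{APP}

We prove Proposition \ref{PROP:sharp}. All functions in this appendix are scalar. Write
\[
f_n=S(t)\phi_n,\qquad f_n^N=m_N(D)f_n,\qquad z^N=\sum_ng_nf_n^N,\qquad z_3^N=\I(z^N,z^N,z^N).
\]
Fix $n$, and let $N$ be so large that $f_n^N=f_n$. Wick's formula gives
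\[
\E\big[\cj{g_n}\jb{z_3^N(t),f_n(t)}_{L^2}\big]=\mp2i\sum_{n'}\int_0^t\!\!\int|f_{n'}^N|^2|f_n|^2\,dx\,dt' .
\]
By Cauchy--Schwarz,
\begin{equation}\label{wick}
\big\|\jb{z_3^N(t),f_n(t)}_{L^2}\big\|_{L^2(\Omega)}\ge2\sum_{n'}\int_0^t\!\!\int|f_{n'}^N|^2|f_n|^2\,dx\,dt' .
\end{equation}
Fix $\chi\in C_c^\infty(B(0,1))$ with $\chi(0)=1$. Note that $\int\psi=1$, $\psi(0)=1$, and $\psi(n)=0$ for $n\in\Z^d\setminus\{0\}$.

\smallskip\noindent
(i) We use single wave packets, as in \cite{SSW}. Let $n_k=10^ke_1$, $A_k=|n_k|^{-s/2}$ and $\ft\phi=\sum_{k\ge1}A_k\chi(\cdot-n_k)$, so that $\phi\in H^s$. Keep only the term $n'=n=n_k$ in \eqref{wick}. By Galilean invariance, it equals $c(t)A_k^4$ with $c(t)>0$. Since $\|f_{n_k}\|_{H^{-s}}\sim A_k|n_k|^{-s}$, we obtain
\[
\liminf_{N\to\infty}\|z_3^N(t)\|_{L^2(\Omega;H^s)}\ges A_k^3|n_k|^s=|n_k|^{-s/2}.
\]
Now let $k\to\infty$.

\smallskip\noindent
(ii) Let $\ft\phi(\xi)=\jb\xi^{-\frac{d-1}2}\big(\log(2+|\xi|^2)\big)^{-\frac12}$. This function belongs to the stated spaces. As $|n|\to\infty$, we have $\ft\phi(n+\zeta)/\ft\phi(n)\to1$ uniformly in $\zeta\in[-1,1]^d$. Hence there is $c>0$ such that, for all large $|n|$,
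\[
|f_n(t',x)|\ges\ft\phi(n)\qquad\text{for }|x|\le c,\quad0\le t'\le c/|n|.
\]
Fix one such $n$. The right-hand side of \eqref{wick} is at least a constant multiple of
\[
\sum_{C\le|n'|\le N/2}\frac{\ft\phi(n')^2}{|n'|}\sim\log\log N .
\]
The random variable in \eqref{wick} is a Gaussian polynomial of degree $3$. By hypercontractivity and the Paley--Zygmund inequality, it is not bounded in probability as $N\to\infty$. Since $f_n(t)$ is a Schwartz function, the claim follows.

\smallskip\noindent
(iii) We use a high-to-low frequency transfer, as in deterministic norm inflation arguments \cite{Kis}. Choose $\frac13<\mu<\min(-s,\frac12)$ and $0<\eps<3\mu-1$. Set
\[
M_k=100^{2^k},\qquad N_k=2M_k,\qquad A_k=M_k^\mu,\qquad t_k=M_k^{-1-\eps}.
\]
With $v_1=e_1$, $v_2=e_1+e_2$ and $v_3=e_2$, define
\[
\ft\phi=\sum_{k\ge1}A_k\sum_{i=1}^3\chi(\cdot-M_kv_i).
\]
Then $\phi\in H^s$, and $m_{N_k}$ retains exactly the first $k$ groups of packets.

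Consider the norm $\sum_n\|P_n\,\cdot\,\|_{L^\infty([0,t_k];L^2)}$. In this norm, $z^{N_k}$ has expected size $O(A_k)$, and $\I$ is bounded with constant $O(t_k)$. Since $t_kA_k^2\to0$, a contraction argument shows that
\[
u_{N_k}=z^{N_k}+z_3^{N_k}+o(t_kA_k^3)\qquad\text{on }[0,t_k],
\]
where the error is understood in probability.

We restrict to the frequencies $|\xi|\le3$, where $z^{N_k}$ vanishes. The only cubic interactions reaching these frequencies have inputs near $(M_jv_1,M_jv_2,M_jv_3)$, up to exchanging the first and the third. Those with $j<k$ contribute $o(t_kA_k^3)$. For $j=k$, the resonance function $2(\xi-\xi_1)\cdot(\xi-\xi_3)$ is $O(M_k)$, and $t_kM_k\to0$. Therefore, in $L^2$ and in probability,
\[
\ind_{\{|D|\le3\}}S(-t_k)u_{N_k}(t_k)=\mp2i\,t_kA_k^3\big(F_1\cj{F_2}F_3+o(1)\big),
\]
where
\[
\ft{F_i}(\zeta)=\chi(\zeta)\sum_{e\in\Z^d}g_{M_kv_i+e}\,\psi(\zeta-e).
\]
The joint law of $(F_1,F_2,F_3)$ does not depend on $k$. Each $F_i$ is real analytic and almost surely nonzero, so $\|F_1\cj{F_2}F_3\|_{L^2}>0$ almost surely. Since $t_kA_k^3=M_k^{3\mu-1-\eps}\to\infty$, the proof is complete. \qed

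\end{document}
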